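\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{convention}[theorem]{Convention}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Tri}{\mathcal{T}}
\newcommand{\Mark}{\mathcal{A}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\Cpx}{\operatorname{Cpx}}
\newcommand{\Cat}{\operatorname{Cat}}
\newcommand{\Var}{\operatorname{Var}}
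\newcommand{\osc}{\operatorname{osc}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\trel}{t_{\mathrm{rel}}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\setminus}{\smallsetminus}

\title[Cell-crossing and the flip walk]
{Cell-crossing and the flip walk on triangulations:\\
averaged completions and Aldous' conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the flip walk on the triangulations of a convex $n$-gon has relaxation time at least $c\,n^{45/29}$.
Since $45/29>3/2$, this disproves Aldous' conjecture that the relaxation time has order $n^{3/2}$, and it improves the lower bound of Molloy--Reed--Steiger by a power of $n$.
We regard a triangulation of a large polygon as a point in the cluster complex of a small one, so that a flip in the small polygon becomes the gradual crossing of a wall.
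By averaging over the completions of partial clusters, we extend any test function continuously across walls of every codimension.
The extension saves a logarithmic factor in energy, and these savings multiply over scales.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setlength\parindent{0pt}
\setlength{\parskip}{5pt}

\section{Introduction}

\subsection{Flip graphs and the flip walk}\

Let $\Tri_n$ be the set of triangulations of a convex $n$-gon $P_n$.
Joining two triangulations when they differ in one diagonal gives an $(n-3)$-regular graph, the \emph{flip graph}.
It occurs in several subjects, for instance as
\begin{itemize}
\item the $1$-skeleton of the associahedron,
\item the rotation graph of binary trees \cite{STT},
\item the Hasse diagram of the Tamari lattice, and
\item the exchange graph of a cluster algebra of type $A_{n-3}$ \cite{FZ}.
\end{itemize}

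The \emph{flip walk} chooses a diagonal uniformly at random and flips it.
Let $\gamma_n$ be the smallest nonzero eigenvalue of the Laplacian of the flip graph.
The \emph{relaxation time} of the walk is $\trel(n)=(n-3)/\gamma_n$.
The following prediction has guided the work on this walk since the 1990s.

\begin{conjecture}[Aldous \cite{Ald94,AldOP}]\label{conj}
The relaxation time $\trel(n)$ has order $n^{3/2}$.
\end{conjecture}

Molloy--Reed--Steiger \cite{MRS} found a bottleneck that gives a lower bound of the predicted order, and they proved the first polynomial upper bound.
The upper bound for the mixing time was reduced to $O(n^5\log n)$ by McShine--Tetali \cite{MT} and to $O(n^3\log^3n)$ by Eppstein--Frishberg \cite{EF}.
Alev--Frishberg--Sarantis--Tetali \cite{AFST} then bounded the relaxation and mixing times by $n^2$ times a power of $\log n$.
We know of no earlier improvement of the lower bound $n^{3/2}$.

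\subsection{Weights and cell-crossing}\

Our construction resembles an idea of Qiu--Tang \cite{QT1,QT2}.
They pass from the exchange graph to the cluster complex, where a mutation becomes the passage of a continuous flow through a wall.
The walls of higher codimension are partial clusters, and what happens at such a wall is described by completing it, in their case by (partial) Bongartz completions.
Here walls are crossed by a random motion in place of their deterministic flows.

Mark a set $A$ of $m$ sides of $P_n$ and contract all other sides.
A triangulation $T$ of $P_n$ turns into a triangulation $T|_A$ of $P_m$, and each diagonal $e$ of $T|_A$ is the image of some number $w_e\ge1$ of diagonals of $T$.
Thus $T$ determines a point
\begin{equation}\label{eq:intro-point}
\sum_{e\in T|_A}w_e\,e
\end{equation}
in the cone over the cluster complex of $P_m$.
As $T$ is flipped, this point moves in small steps, and it can leave its cell only through a wall where one of the weights has run down.

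Now let $F$ be a function on $\Tri_m$.
The function $T\mapsto F(T|_A)$ jumps at the walls, and its energy leads to the exponent $3/2$.
We remove the jumps as follows.
Keep each diagonal $e$ with a probability $\chi(w_e)$ that grows like $\log w_e$, and average $F$ over all completions of the resulting partial cluster.
A weight equal to $w$ is changed by only $O(w)$ flips, so the energy cost of this interpolation is governed by $\sum_w w(\chi(w)-\chi(w-1))^2$.
This sum can be made arbitrarily small.
Table~\ref{table} summarizes the passage between the two polygons.

\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{@{}p{.44\linewidth}p{.50\linewidth}@{}}
\hline
\textbf{Exchange graph of $P_m$} & \textbf{Cluster complex of $P_m$, seen from $P_n$}\\
\hline
Triangulation & Cell containing the point \eqref{eq:intro-point}\\
Flip & Cell-crossing, spread over many flips in $P_n$\\
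Partial triangulation $\vv$ & Wall, of arbitrary codimension\\
Mean of $F$ over the completions of $\vv$ & Value of the extension $\widehat F$ on the wall\\
Energy $\En_m(F)$ & Energy $\En_n(R_{m,n}F)$\\
\hline
\end{tabular}
\medskip
\caption{From flips to cell-crossings.}\label{table}
\end{table}

We do not use the foliations of \cite{QT2} themselves.
Bongartz completions serve only as the endpoints of the paths in Lemma~\ref{lem:fan}; elsewhere we average over all completions, because this preserves the uniform measure.
Two further ingredients are classical.
The logarithmic cut-off is the one that proves the recurrence of $\mathbb Z^2$, cf.~\cite{LyP}.
The fact that a subtree spanned by random leaves of a uniform binary tree is again uniform underlies R\'emy's algorithm \cite{Rem}.

\subsection{Main results}\

\paragraph{\textbf{Renormalization}}\

Averaging over $A$, the two constructions above give linear operators $U_{m,n}$ (no smoothing) and $R_{m,n}$ (with smoothing) from functions on $\Tri_m$ to functions on $\Tri_n$.
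Write $\En_n$ for the Dirichlet form of the flip graph and $\|\cdot\|$ for the $L^2$-norm of the uniform measure.

\begin{theorem}[Theorem~\ref{thm:renorm}]
If $m\ge4$ and $n-2\ge2^{58}(m-2)$, then every $F\colon\Tri_m\to\RR$ satisfies
\[
\En_n(R_{m,n}F)\le\frac18\sqrt{\frac{m-2}{n-2}}\;\En_m(F),
\qquad
\|R_{m,n}F-U_{m,n}F\|^2\le2^{-8}\,\En_m(F).
\]
\end{theorem}

The square root is the scaling predicted by Conjecture~\ref{conj}.
The factor $1/8$ is the gain.
It is uniform in $m$ and $F$, so it can be collected once on each scale.

\paragraph{\textbf{Spectral gap}}\

\begin{theorem}[Theorem~\ref{thm:gap}]
There is a constant $c>0$ such that
\[
\trel(n)\ge c\,n^{45/29}\ge c\,n^{1.55}\qquad\text{for all }n\ge4.
\]
In particular, Conjecture~\ref{conj} is false, even up to powers of $\log n$.
\end{theorem}

The same lower bound holds for the mixing time and for the flip walk on the cyclohedron, cf.\ Corollaries~\ref{cor:mix} and~\ref{cor:B}.
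We have not optimized the exponent, and we do not determine its true value.

\subsection{Organization of the paper}\

\begin{itemize}
\item Section~\ref{sec:pre} fixes notation and estimates how much a function varies over the completions of a partial triangulation.
\item Section~\ref{sec:res} studies the law of the point \eqref{eq:intro-point}.
\item Section~\ref{sec:ext} constructs the extension across walls and proves the renormalization inequality.
\item Section~\ref{sec:gap} iterates this inequality.
\item Appendix~\ref{app} treats the function on $\Tri_4$ from which the iteration starts.
\end{itemize}

\subsection{Notation list}\

\begin{center}
\renewcommand{\arraystretch}{1.15}
\begin{tabular}{@{}p{.24\linewidth}p{.70\linewidth}@{}}
\hline
Notation & Meaning\\
\hline
$\Tri_n$; $\mu_dT$ & Triangulations of $P_n$; the flip of $T$ at $d$.\\
$\En_n$; $\gamma_n$ & Dirichlet form and spectral gap of the flip graph.\\
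$\ol F(\vv)$ & Mean of $F$ over the completions of $\vv$.\\
$\osc(S,J)$ & Oscillation of $F$ over the completions of $S\setminus J$.\\
$\Mark_{m,n}$ & Sets of $m$ sides of $P_n$ that contain the side $1$.\\
$T|_A$; $w^A_e$ & Restriction of $T$ to $A$; weight of a diagonal $e$.\\
$\rho$ & The number $\sqrt{(m-2)/(n-2)}$.\\
$\chi$; $\widehat F$ & Cut-off function; extension of $F$ across the walls.\\
$U_{m,n}$; $R_{m,n}$ & Lifting operator and its smoothed version.\\
\hline
\end{tabular}
\end{center}

\section{Preliminaries on triangulations}\label{sec:pre}

\begin{convention}
Random elements of finite sets are uniform unless we say otherwise, and $\|f\|^2=\EE f^2$.
Logarithms are natural.
We write $\Cat_j$ for the $j$th Catalan number, so that $\Cat_j\le4^{j-1}$ for $j\ge1$.
Braces around singletons are often omitted.
\end{convention}

\subsection{The cluster complex of a polygon}\

Number the sides of $P_n$ cyclically by $1,\ldots,n$.
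A diagonal is the same as a partition of the sides into two cyclic intervals, each with at least two elements.
A \emph{partial triangulation}, or partial cluster, is a set of pairwise non-crossing diagonals.
These sets are the simplices of the \emph{cluster complex} $\Cpx(P_n)$.
The maximal ones are the triangulations; there are $\Cat_{n-2}$ of them, each with $n-3$ diagonals.
For $d\in T$, the flip $\mu_dT$ is the other triangulation that contains $T\setminus d$.

The \emph{dual tree} of $T$ has a leaf for each side, a trivalent vertex for each triangle and an inner edge for each diagonal.
This identifies $\Tri_n$ with the set of plane trivalent trees with $n$ leaves, one of which is distinguished as the leaf $1$.

\subsection{Energy}\

The \emph{energy} of $f\colon\Tri_n\to\RR$ is
\[
\En_n(f)=\frac12\,\EE_T\sum_{d\in T}\bigl(f(T)-f(\mu_dT)\bigr)^2 .
\]
It is a convex function of $f$, and the variational principle reads
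\begin{equation}\label{eq:var}
\gamma_n=\min\bigl\{\En_n(f)/\Var(f)\ :\ f\text{ non-constant}\bigr\}.
\end{equation}
We will also need the Efron--Stein inequality \cite{ES}: if $g$ is a function of finitely many independent variables, then $\Var(g)\le\sum_i\EE\Var_i(g)$, where $\Var_i$ is the variance in the $i$th variable with the others fixed.

\subsection{Completions}\label{sec:compl}\

Fix $m\ge4$ and $F\colon\Tri_m\to\RR$.
A partial triangulation $\vv$ cuts $P_m$ into convex polygons, its \emph{regions}.
A \emph{completion} of $\vv$ is a triangulation containing $\vv$, that is, a choice of a triangulation of each region.
Denote by $\ol F(\vv)$ the mean of $F$ over all completions of $\vv$.

\begin{definition}
Let $S\in\Tri_m$.
A nonempty subset $J\subset S$ is \emph{connected} if it is the edge set of a subtree of the dual tree.
Equivalently, $S\setminus J$ has exactly one non-triangular region, which is then a $(|J|+3)$-gon.
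For such $J$, put
\[
\osc(S,J)=\max_{S'\supset S\setminus J}F(S')-\min_{S'\supset S\setminus J}F(S').
\]
\end{definition}

Any subset $I\subset S$ is the disjoint union of its connected \emph{components}, one in each non-triangular region of $S\setminus I$.

\begin{lemma}\label{lem:fan}
If $J\subset S$ is connected and $|J|=k$, then any two completions of $S\setminus J$ are joined by at most $2k$ flips that fix $S\setminus J$.
\end{lemma}

\begin{proof}
Choose a vertex $o$ of the non-triangular region $Q$.
If a triangulation of $Q$ is not the fan at $o$, then one of its triangles at $o$ has a diagonal of $Q$ as its opposite side.
Flipping this diagonal raises the number of diagonals at $o$ by one.
So every completion reaches the fan in at most $k$ flips.
\end{proof}

This is the fan argument of \cite{STT}.
For a suitable $o$, the fan is the Bongartz completion \cite{CGY} of $S\setminus J$ with respect to a fan triangulation of $P_m$.

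\begin{lemma}\label{lem:Omega}
Put
\[
\Omega_k=\EE_S\sum_{J\subset S\text{ connected},\ |J|=k}\osc(S,J)^2 .
\]
Then $\Omega_1=2\En_m(F)$, and $\Omega_k\le8k\,16^k\,\En_m(F)$ for all $k\ge1$.
\end{lemma}

\begin{proof}
The first claim is the definition of $\En_m$.
For the second, write $\vv=S\setminus J$, and take a shortest path through completions of $\vv$ from a maximum of $F$ to a minimum.
By Lemma~\ref{lem:fan} and the Cauchy--Schwarz inequality,
\[
\osc(S,J)^2\le k\sum_{S'\supset\vv}\ \sum_{e\in S'\setminus\vv}\bigl(F(S')-F(\mu_eS')\bigr)^2,
\]
where we used that the double sum counts every flip twice.

Now sum over $(S,J)$.
Each $\vv$ arises from $\Cat_{k+1}\le4^k$ pairs $(S,J)$.
A given pair $(S',e)$ occurs for as many $\vv$ as there are subtrees of the dual tree of $S'$ with $k$ inner edges, one of which is $e$.
Removing $e$ splits such a subtree into two binary trees with $k+1$ vertices in total.
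So their number is at most
\[
\sum_{i=1}^k\Cat_i\Cat_{k+1-i}\le\Cat_{k+2}\le4^{k+1}.
\]
Hence $\Omega_k\le k\cdot4^k\cdot4^{k+1}\cdot2\En_m(F)$.
\end{proof}

For a non-triangular region $Q$ of $\vv$ and a completion $S$ of $\vv$, let $S_Q$ be the set of diagonals of $S$ inside $Q$.
Denote by $O(\vv,Q)$ the mean of $\osc(S,S_Q)^2$ over all completions $S$ of $\vv$.
Put $c_1=1/4$ and $c_k=1$ for $k\ge2$.

\begin{lemma}\label{lem:local}
Let $\vv$ be a partial triangulation of $P_m$.
\begin{enumerate}
\item If $e$ is a diagonal of a region $Q$ of $\vv$ with $k+3$ sides, then
\[
\bigl(\ol F(\vv\cup e)-\ol F(\vv)\bigr)^2\le c_k\,O(\vv,Q).
\]
\item The variance of $F$ over the completions of $\vv$ is at most $\sum_QO(\vv,Q)$, where $Q$ runs through the non-triangular regions.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Fix triangulations of all regions other than $Q$.
Compare the mean of $F$ over the triangulations of $Q$ containing $e$ with its mean over all triangulations of $Q$.
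The two means differ by at most the oscillation of $F$ over the triangulations of $Q$, and by exactly half of it when $k=1$.
Averaging their difference over the other regions gives $\ol F(\vv\cup e)-\ol F(\vv)$.
The claim follows from Jensen's inequality.

(2) In a uniform completion, the regions are triangulated independently.
Apply the Efron--Stein inequality, and bound each variance by the square of the oscillation.
\end{proof}

\section{Restrictions as points of the cluster complex}\label{sec:res}

Throughout this section, $4\le m\le n$ and $\rho=\sqrt{(m-2)/(n-2)}$.

\subsection{Restrictions and weights}\

Let $\Mark_{m,n}$ be the set of $m$-element subsets of $\{1,\ldots,n\}$ that contain $1$.
We identify $A\in\Mark_{m,n}$ with the set of sides of $P_m$, in increasing order.
A diagonal $d$ of $P_n$ induces a partition of $A$.
If both parts have at least two elements, this partition is a diagonal $e$ of $P_m$, and we say that $d$ \emph{lies over} $e$.

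\begin{definition}
Let $\uu$ be a partial triangulation of $P_n$.
The \emph{weight} $w^A_e(\uu)$ of a diagonal $e$ of $P_m$ is the number of diagonals of $\uu$ lying over $e$.
The \emph{restriction} of $\uu$ is $\uu|_A=\{e:w_e^A(\uu)>0\}$.
\end{definition}

For $T\in\Tri_n$, take the subtree of the dual tree spanned by the leaves in $A$ and suppress its bivalent vertices.
The result is the dual tree of $T|_A$, and the edge $e$ comes from a path of length $w^A_e(T)$.
So $T|_A\in\Tri_m$, and $\uu|_A$ is always a partial triangulation.
Thus $w^A(\uu)=\sum_ew^A_e(\uu)\,e$ is a point of the cone over $\Cpx(P_m)$.
It is clear from the definition that restricting to $B$ and then to a subset $A$ of $B$ is the same as restricting to $A$.

\subsection{The law of the weights}\

\begin{proposition}\label{prop:law}
Let $T\in\Tri_n$ and $A\in\Mark_{m,n}$ be uniform and independent.
Put $S=T|_A$ and $w_e=w_e^A(T)$.
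\begin{enumerate}
\item The triangulation $S$ is uniform in $\Tri_m$.
Given $S$, the vector $(w_e)_{e\in S}$ has a law that is invariant under permutations of the coordinates and is the same for all $S$.
\item For distinct $e_1,\ldots,e_k\in S$ and positive integers $b_1,\ldots,b_k$,
\[
\PP\bigl(w_{e_1}=b_1,\ldots,w_{e_k}=b_k\mid S\bigr)\le\rho^k .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
The dual tree of $S$ has $N=2m-3$ edges, counting those that end in a leaf.
The pairs $(T,A)$ with $T|_A=S$ are obtained, each exactly once, as follows.
Replace each of these $N$ edges $e$ by a path of some length $w_e\ge1$.
At each of the $w_e-1$ new vertices, attach a nonempty plane binary tree on one of the two sides of the path.
The attached trees must have $u=n-m$ leaves in total, and these are the leaves outside $A$.
The position of the leaf $1$ then determines the numbering of all leaves.

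Plane binary trees, counted by leaves, have generating function $(1-\sqrt{1-4x})/2$.
So an attached tree together with its side has generating function $z=1-\sqrt{1-4x}$, a series with non-negative coefficients.
The number of pairs $(T,A)$ with given $S$ and given lengths of all $N$ paths is therefore
\[
[x^u]\,z^{\sum_e(w_e-1)}.
\]
This is symmetric in the lengths and independent of $S$, which proves (1).

For $K\ge1$, put
\[
Z_K=[x^u](1-z)^{-K}=[x^u](1-4x)^{-K/2}=\frac{2^u}{u!}\prod_{i=0}^{u-1}(K+2i).
\]
With $s=\sum_i(b_i-1)$, the probability in (2) equals $[x^u]\,z^s(1-z)^{-(N-k)}/Z_N$.
Since $k\le m-3<N$, the coefficients of $(1-z)^{-(N-k)}$ as a series in $z$ are non-decreasing.
Hence this series dominates $z^s(1-z)^{-(N-k)}$ coefficientwise in $z$, and thus also in $x$.
So the probability is at most $Z_{N-k}/Z_N$.
Finally, for $2\le K\le N$,
\[
\Bigl(\frac{Z_{K-1}}{Z_K}\Bigr)^2
\le\prod_{i=0}^{u-1}\frac{K-1+2i}{K+2i}\cdot\frac{K+2i}{K+1+2i}
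=\frac{K-1}{K-1+2u}\le\frac{N-1}{N-1+2u}=\rho^2 .\qedhere
\]
\end{proof}

\subsection{The lifting operator}\

\begin{definition}
For $F\colon\Tri_m\to\RR$, define $U_{m,n}F\colon\Tri_n\to\RR$ by
\[
U_{m,n}F(T)=\EE_A\,F(T|_A),\qquad A\in\Mark_{m,n}.
\]
\end{definition}

\begin{corollary}\label{cor:U}
The operator $U_{m,n}$ preserves means, and $\|U_{m,n}F\|\le\|F\|$.
Moreover, $U_{m,n}U_{l,m}=U_{l,n}$ for $4\le l\le m\le n$.
\end{corollary}

\begin{proof}
The first sentence follows from Proposition~\ref{prop:law}(1) and Jensen's inequality.
For the second, choose $B\in\Mark_{m,n}$ uniformly and then a uniform $l$-element subset of $B$ containing $1$.
This subset is uniform in $\Mark_{l,n}$.
\end{proof}

\section{Extension across walls and renormalization}\label{sec:ext}

In this section we fix
\[
M=2^{58},\qquad D=2^{16},\qquad\delta=2^{-16}.
\]
We assume that $m\ge4$ and $n-2\ge M(m-2)$, so that $\rho\le2^{-29}$.
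We also fix $F\colon\Tri_m\to\RR$ and keep the notation of Section~\ref{sec:compl}.

\subsection{The extension}\

Define the cut-off function
\[
\chi(w)=\begin{cases}
0,&0\le w\le1,\\
\log w/\log D,&1\le w\le D,\\
1,&w\ge D.
\end{cases}
\]

\begin{definition}\label{def:ext}
Let $w=\sum_ew_e\,e$ be a point of the cone over $\Cpx(P_m)$.
Let $V$ be the random partial triangulation that contains each diagonal $e$ independently with probability $\chi(w_e)$.
The \emph{extension} of $F$ is $\widehat F(w)=\EE\,\ol F(V)$.
For $A\in\Mark_{m,n}$ and a partial triangulation $\uu$ of $P_n$, put
\[
\Phi_A(\uu)=\widehat F\bigl(w^A(\uu)\bigr).
\]
The \emph{smoothed lift} of $F$ is the function $R_{m,n}F(T)=\EE_A\,\Phi_A(T)$ on $\Tri_n$.
\end{definition}

The function $\widehat F$ is continuous on the whole cone.
It equals $F(S)$ at those points over the cell of $S$ whose weights are all at least $D$.
Two sums measure the cost of the cut-off.

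\begin{lemma}\label{lem:cut}
For integers $w\ge1$, put $a(w)=w\,(\chi(w)-\chi(w-1))^2$. Then
\[
\alpha:=\sum_{w\ge1}a(w)<0.099,\qquad
\beta:=\sum_{w\ge1}\bigl(1-\chi(w)\bigr)<2^{13}.
\]
In particular, $\rho\beta\le\delta$.
\end{lemma}

\begin{proof}
We have $a(w)=0$ unless $2\le w\le D$.
The inequality $\log t\le(t-1)/\sqrt t$ for $t\ge1$ gives $w\log^2\frac w{w-1}\le\frac1{w-1}$.
Since $11.09<\log D<11.1$,
\[
\alpha\le\frac{1+\log D}{\log^2D}<0.099 .
\]
Since $D!\ge(D/\mathrm e)^D$, we also have $\beta=\log(D^D/D!)/\log D\le D/\log D<2^{13}$.
\end{proof}

\subsection{The random wall}\

Let $T,A,S$ and $w_e$ be as in Proposition~\ref{prop:law}.
Let $V\subset S$ be the random partial triangulation attached to the point $w^A(T)$ in Definition~\ref{def:ext}, and put $I=S\setminus V$.

\begin{lemma}\label{lem:wall}
The following hold.
\begin{enumerate}
\item Given $V$, the triangulation $S$ is uniform among the completions of $V$.
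\item There is a function $q\ge0$ such that, for all $S$, all $e\in S$ and all $\vv\subset S\setminus e$,
\[
\EE\bigl[a(w_e)\,\one\{V\setminus e=\vv\}\mid S\bigr]=q(|\vv|).
\]
\item For $e\in J\subset S$,
\[
\PP(J\subset I\mid S)\le\delta^{|J|},\qquad
\EE\bigl[a(w_e)\,\one\{J\setminus e\subset I\}\mid S\bigr]\le\rho\alpha\,\delta^{|J|-1}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By the symmetry in Proposition~\ref{prop:law}(1), the probability $\PP(V=\vv\mid S)$, for $\vv\subset S$, depends only on $|\vv|$.
As $S$ is uniform, this gives (1).
The same symmetry gives (2).

The two quantities in (3) are the conditional expectations of
\[
\prod_{e'\in J}\bigl(1-\chi(w_{e'})\bigr)
\qquad\text{and}\qquad
a(w_e)\prod_{e'\in J\setminus e}\bigl(1-\chi(w_{e'})\bigr).
\]
Sum over the possible values of the weights in $J$ and apply Proposition~\ref{prop:law}(2).
This gives the bounds $(\rho\beta)^{|J|}$ and $\rho\alpha(\rho\beta)^{|J|-1}$, and $\rho\beta\le\delta$.
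\end{proof}

\subsection{Cell-crossing and energy}\

Two triangulations related by a flip share a wall of $\Cpx(P_n)$, and $\Phi_A$ is defined on that wall too.
This lets us treat all flips at once, whether or not they change $T|_A$.

\begin{lemma}\label{lem:cross}
We have
\[
\En_n(R_{m,n}F)\le2\,\EE\sum_{e\in S}a(w_e)\bigl(\ol F(V\cup e)-\ol F(V\setminus e)\bigr)^2 .
\]
\end{lemma}

\begin{proof}
By convexity, $\En_n(R_{m,n}F)\le\EE_A\,\En_n(\Phi_A)$.
Let $T'=\mu_dT$ and let $d'$ be its new diagonal, so that $T\setminus d=T'\setminus d'$.
Then
\[
\bigl(\Phi_A(T)-\Phi_A(T')\bigr)^2\le
2\bigl(\Phi_A(T)-\Phi_A(T\setminus d)\bigr)^2+2\bigl(\Phi_A(T')-\Phi_A(T'\setminus d')\bigr)^2 .
\]
Since $(T,d)\mapsto(T',d')$ is a bijection on such pairs,
\begin{equation}\label{eq:wall}
\En_n(\Phi_A)\le2\,\EE_T\sum_{d\in T}\bigl(\Phi_A(T)-\Phi_A(T\setminus d)\bigr)^2 .
\end{equation}
If $d$ lies over no diagonal of $P_m$, its term vanishes.If $d$ lies over $e$, removing it lowers $w_e$ by one and leaves all other weights unchanged.
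As $\widehat F$ is affine in $\chi(w_e)$,
\[
\Phi_A(T)-\Phi_A(T\setminus d)
=\bigl(\chi(w_e)-\chi(w_e-1)\bigr)\,\EE\bigl[\ol F(V\cup e)-\ol F(V\setminus e)\mid T,A\bigr].
\]
Exactly $w_e$ diagonals $d$ lie over $e$.
Substitute into \eqref{eq:wall}, apply Jensen's inequality and average over $A$.
\end{proof}

\begin{theorem}\label{thm:renorm}
We have
\begin{align}
\En_n(R_{m,n}F)&\le\frac\rho8\,\En_m(F),\label{eq:energy}\\
\|R_{m,n}F-U_{m,n}F\|^2&\le2^{-8}\,\En_m(F).\label{eq:close}
\end{align}
\end{theorem}

\begin{proof}
We begin with \eqref{eq:energy}.
Group the terms in Lemma~\ref{lem:cross} according to $\vv=V\setminus e$.
By Lemma~\ref{lem:wall}(2),
\begin{equation}\label{eq:group}
\En_n(R_{m,n}F)\le\frac2{|\Tri_m|}\sum_{\vv}q(|\vv|)
\sum_{S\supset\vv}\ \sum_{e\in S\setminus\vv}\bigl(\ol F(\vv\cup e)-\ol F(\vv)\bigr)^2,
\end{equation}
where $\vv$ runs through the non-maximal partial triangulations of $P_m$.

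Fix $\vv$.
If a region $Q$ of $\vv$ has $k_Q+3$ sides, then every completion has $k_Q$ diagonals inside $Q$.
By Lemma~\ref{lem:local}(1) and the definition of $O(\vv,Q)$, the inner double sum in \eqref{eq:group} is at most
\[
\sum_{S\supset\vv}\ \sum_Qk_Q\,c_{k_Q}\,O(\vv,Q)
=\sum_{S\supset\vv}\ \sum_{J\text{ component of }S\setminus\vv}|J|\,c_{|J|}\osc(S,J)^2 .
\]
Now fix $S$ and a connected $J\subset S$ instead, and choose $e\in J$.
Every $\vv$ for which $J$ is a component of $S\setminus\vv$ is contained in $S\setminus J$.
By Lemma~\ref{lem:wall}(2) and (3),
\[
\sum_{\vv\subset S\setminus J}q(|\vv|)
=\EE\bigl[a(w_e)\,\one\{J\setminus e\subset I\}\mid S\bigr]\le\rho\alpha\,\delta^{|J|-1}.
\]
Combining these bounds with Lemma~\ref{lem:Omega}, we obtain
\[
\En_n(R_{m,n}F)\le2\rho\alpha\sum_{k\ge1}k\,c_k\,\delta^{k-1}\Omega_k
\le\rho\alpha\Bigl(1+256\sum_{k\ge2}k^2(16\delta)^{k-1}\Bigr)\En_m(F).
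\]
Here $16\delta=2^{-12}$.
In the bracket, the term $k=2$ contributes $1/4$, and the terms $k\ge3$ together contribute less than $0.01$.
As $1.26\cdot0.099<1/8$, this proves \eqref{eq:energy}.

For \eqref{eq:close}, note that
\[
R_{m,n}F(T)-U_{m,n}F(T)=\EE\bigl[\ol F(V)-F(S)\mid T\bigr].
\]
By Jensen's inequality, Lemma~\ref{lem:wall}(1) and Lemma~\ref{lem:local}(2),
\[
\|R_{m,n}F-U_{m,n}F\|^2\le\EE\Var\bigl(F(S)\mid V\bigr)
\le\EE\sum_QO(V,Q)=\EE\sum_{J\text{ component of }I}\osc(S,J)^2 .
\]
By Lemma~\ref{lem:wall}(3) and Lemma~\ref{lem:Omega}, the last expression is at most
\[
\sum_{k\ge1}\delta^k\Omega_k\le8\sum_{k\ge1}k\,2^{-12k}\,\En_m(F)\le2^{-8}\,\En_m(F).\qedhere
\]
\end{proof}

\section{The spectral gap via iteration}\label{sec:gap}

\subsection{The main estimate}\

Let $F_0$ take the values $1$ and $-1$ on the two triangulations of $P_4$.
Then $\En_4(F_0)=2$.
By Proposition~\ref{prop:A1} in the appendix, the lifts of $F_0$ do not fade out:
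\begin{equation}\label{eq:base}
\Var(U_{4,n}F_0)\ge\frac2{35}\qquad\text{for all }n\ge4.
\end{equation}
We will approximate $U_{4,n}F_0$ by a function of very small energy.

\begin{theorem}\label{thm:gap}
There are constants $C,c>0$ such that, for all $n\ge4$,
\[
\gamma_n\le C\,n^{-16/29}\qquad\text{and}\qquad\trel(n)\ge c\,n^{45/29}.
\]
\end{theorem}

\begin{proof}
It suffices to prove the first inequality for $n\ge2+2M$, where $M=2^{58}$.
Let $K\ge1$ be the largest integer with $2+2M^K\le n$.
Put
\[
n_j=2+2M^j\quad(0\le j<K),\qquad n_K=n.
\]
Then $n_0=4$ and $n_{j+1}-2\ge M(n_j-2)$.
Define $f_j\colon\Tri_{n_j}\to\RR$ by
\[
f_0=F_0,\qquad f_{j+1}=R_{n_j,n_{j+1}}f_j .
\]
At each step $\rho\le2^{-29}$, so \eqref{eq:energy} gives
\begin{equation}\label{eq:decay}
\En_{n_j}(f_j)\le2\cdot2^{-32j}.
\end{equation}
By Corollary~\ref{cor:U}, we have the telescoping sum
\[
f_K-U_{4,n}F_0=\sum_{j=0}^{K-1}U_{n_{j+1},n}\bigl(f_{j+1}-U_{n_j,n_{j+1}}f_j\bigr).
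\]
The operators $U$ are contractions.
Hence \eqref{eq:close} and \eqref{eq:decay} yield
\[
\|f_K-U_{4,n}F_0\|\le\sum_{j\ge0}\frac{\sqrt2}{16}\,2^{-16j}<0.09 .
\]
Together with \eqref{eq:base}, this shows that
\[
\Var(f_K)^{1/2}\ge\sqrt{2/35}-0.09>1/7.
\]
So \eqref{eq:var} and \eqref{eq:decay} give
\[
\gamma_n\le98\cdot2^{-32K}=98\,(M^K)^{-16/29}.
\]
The maximality of $K$ means that $M^K>(n-2)/(2M)$, and the theorem follows.
\end{proof}

\begin{remark}
The function $f_K$ cannot be replaced by the indicator function of a set.
Indeed, Eppstein--Frishberg \cite{EF} showed that the edge expansion of the flip graph is at least a constant times $1/(\sqrt n\log n)$.
So no bottleneck gives a lower bound beyond $n^{3/2}\log n$, and the spectral gap is smaller than the edge expansion by a power of $n$.
\end{remark}

\subsection{Consequences}\

The \emph{lazy} flip walk stays put with probability $1/2$ at each step.
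Its mixing time is the first time at which, from every starting point, its law is within $1/4$ of the uniform law in total variation.

\begin{corollary}\label{cor:mix}
The mixing time of the lazy flip walk on $\Tri_n$ is at least $c'n^{45/29}$ for some $c'>0$.
\end{corollary}

\begin{proof}
The lazy walk is reversible and has relaxation time $2\trel(n)$.
By \cite[Thm.~12.5]{LP}, its mixing time is at least $(2\trel(n)-1)\log2$.
\end{proof}

The exchange graph of type $B_{n-1}$ is the graph of the cyclohedron.
Its vertices are the centrally symmetric triangulations of $P_{2n}$, and each edge flips either the unique diameter or a symmetric pair of diagonals \cite{FZ}.
It is $(n-1)$-regular.

\begin{corollary}\label{cor:B}
For $n\ge4$, simple random walk on this graph has relaxation time at least $c\,n^{45/29}$.
\end{corollary}

\begin{proof}
Cut a symmetric triangulation along its diameter and take the dual tree of one half.
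Delete the leaf corresponding to the diameter, suppress the resulting bivalent vertex, and number the other leaves modulo $n$.
This defines a map $\pi$ to $\Tri_n$.
The deleted leaf can be put back on either side of any of the $2n-3$ edges, so all fibers of $\pi$ have the same size.

Flipping the diameter, or an inner edge at the suppressed vertex, does not change the image under $\pi$.
The remaining flips induce flips of the image at distinct diagonals.
Hence, for any $f\colon\Tri_n\to\RR$, the function $f\circ\pi$ has the same variance as $f$ and energy at most $\En_n(f)$.
So the spectral gap of the Laplacian is at most $\gamma_n$, and Theorem~\ref{thm:gap} applies.
\end{proof}

\begin{remark}
Together with \cite{AFST}, Theorem~\ref{thm:gap} places every limit point of $\log\trel(n)/\log n$ in the interval $[45/29,2]$.
We leave open whether the limit exists and what its value is.
\end{remark}

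\appendix

\section{The \texorpdfstring{$A_1$}{A1}-example}\label{app}

The cone over $\Cpx(P_4)$ is a line, made up of one ray for each of the two diagonals.
Let $F_0=1$ on the diagonal that separates the sides $\{2,3\}$ from $\{4,1\}$, and $F_0=-1$ on the other.
The only wall is the origin, where $\ol{F_0}=0$.
So the extension $\widehat{F_0}$ equals $\chi(w)$ on the first ray and $-\chi(w)$ on the second.
It remains to prove \eqref{eq:base}.

\begin{proposition}\label{prop:A1}
The variance of $X_n=U_{4,n}F_0$ is non-increasing in $n$ and tends to $2/35$.
\end{proposition}

\begin{proof}
By Corollary~\ref{cor:U}, the function $X_n$ has mean zero and $\|X_n\|$ is non-increasing.
We have
\[
\|X_n\|^2=\EE\bigl[F_0(T|_A)\,F_0(T|_{A'})\bigr]
\]
for independent $T\in\Tri_n$ and $A,A'\in\Mark_{4,n}$.
With probability $1-O(1/n)$, the sets $A$ and $A'$ meet only in $1$.
Conditionally on this event, $A\cup A'$ is uniform in $\Mark_{7,n}$, and the splitting of its six elements other than $1$ into two triples is uniform and independent of it.
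By Proposition~\ref{prop:law}(1), the restriction $T|_{A\cup A'}$ is then uniform in $\Tri_7$.

Root the dual tree of an element of $\Tri_7$ at the leaf $1$.
This gives one of the $42$ plane binary trees with six leaves.
For a triple $B$ of these leaves, let $y(B)$ be their last common ancestor.
The value of $F_0$ on the restriction to $B\cup1$ is $\sgn(B)=1$ if two leaves of $B$ lie in the left subtree of $y(B)$, and $\sgn(B)=-1$ otherwise.
Therefore
\[
\lim_{n\to\infty}\|X_n\|^2=\frac1{20}\,\EE\sum_{(B,B')}\sgn(B)\sgn(B'),
\]
where the sum runs over the $20$ ordered splittings of the six leaves into two triples.

Exchange the two subtrees at each inner vertex, independently with probability $1/2$, and carry the leaves along.
This preserves the uniform law on trees, and it reverses $\sgn(B)$ exactly when an exchange is made at $y(B)$.
So the splittings with $y(B)\ne y(B')$ contribute zero to the expectation.
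For the others, $y(B)=y(B')$ is the top vertex.
Let its two subtrees have $l$ and $r$ leaves.
\begin{itemize}
\item If $(l,r)=(4,2)$ or $(2,4)$, there are $12$ such splittings, each with product $1$.
Each of the two cases occurs for $5$ trees.
\item If $(l,r)=(3,3)$, there are $18$ such splittings, each with product $-1$.
This case occurs for $4$ trees.
\item If $(l,r)=(5,1)$ or $(1,5)$, there are none.
\end{itemize}
The limit is thus
\[
\frac{2\cdot5\cdot12-4\cdot18}{42\cdot20}=\frac2{35}.\qedhere
\]
\end{proof}

\end{document}
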